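\documentclass[a4paper]{amsart}
\usepackage{enumerate,amssymb}

\newtheorem{MainTheorem}{Theorem}
\renewcommand{\theMainTheorem}{\Alph{MainTheorem}}
\newtheorem{MainCorollary}[MainTheorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{MT}{Minc's Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\lf}{\mathsf{l}}
\newcommand{\rt}{\mathsf{r}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\col}{\mathsf{col}}
\DeclareMathOperator{\Mk}{\mathsf{Mk}}

\title[A minimal tree-like continuum]{A minimal homeomorphism of a tree-like continuum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37B05, 37B45; Secondary: 54F50, 54H25}
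\keywords{Minimal homeomorphism, tree-like continuum, fixed point property, strictly ergodic model}

\begin{document}

\begin{abstract}
Bellamy found a tree-like continuum without the fixed point property, and Minc found one with a homeomorphism that has no periodic points.

We consider the strongest form that this phenomenon could take: \emph{can all the orbits of a homeomorphism of a nondegenerate tree-like continuum be dense?}

We show that they can. The homeomorphism can even be chosen to reproduce the invariant measures of any given minimal Cantor system.

As a consequence, every ergodic automorphism of a nonatomic Lebesgue space has a strictly ergodic model on a tree-like continuum.
\end{abstract}
\maketitle

\section{Introduction}

We study homeomorphisms of the one-dimensional continua that have no loops at any scale. A \emph{continuum} is a nonempty compact connected metric space. It is \emph{nondegenerate} if it has more than one point.

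\begin{definition}
A continuum $X$ is \emph{tree-like} if, for every $\varepsilon>0$, there is a continuous map from $X$ to a finite tree all of whose fibres have diameter less than $\varepsilon$.
\end{definition}

\begin{definition}
A homeomorphism $T$ of a compact metric space is \emph{minimal} if all its orbits are dense. We write $\cM(T)$ for the set of its invariant Borel probability measures, with the weak$^*$ topology. A minimal homeomorphism with only one such measure is \emph{strictly ergodic}.
\end{definition}

The problem of deciding which spaces carry a minimal homeomorphism goes back at least to Gottschalk \cite{Go}; see \cite{DSS} for a recent account. The one-dimensional examples include the circle, the solenoids, the pseudo-circle \cite{Han}, and the continua of \cite{AMM,BCO,DST}. Each of them maps essentially onto the circle. Deeley, Putnam and Strung \cite{DPS} showed that a nondegenerate minimal continuum can have the \v{C}ech cohomology and the $K$-theory of a point. Their spaces are built from odd-dimensional spheres and have dimension at least two.

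For tree-like continua the first obstacle is the fixed point property. It holds for arc-like continua \cite{Ham} and for hereditarily decomposable tree-like continua \cite{Ma}. Whether it holds for all tree-like continua was a well-known problem (see \cite{Bi}) until Bellamy \cite{Be} gave a counterexample. Further examples appear in \cite{OR,HH}. In the direction that concerns us, the strongest result we know is the following.

\begin{MT}[\cite{Mi}]
There is a tree-like continuum which admits a homeomorphism without periodic points.
\end{MT}

The minimal sets of such a homeomorphism are infinite, but they need not be connected. So the theorem leaves a question which, as far as we know, has remained open: \emph{does some nondegenerate tree-like continuum admit a minimal homeomorphism?} Our main result answers it.

\begin{MainTheorem}\label{ThA}
There exists a minimal homeomorphism of a nondegenerate tree-like continuum.
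\end{MainTheorem}

A tree-like continuum is an inverse limit of trees, so it has the cohomology and the $K$-theory of a point. Thus Theorem~\ref{ThA} also gives a minimal space that is point-like in the sense of \cite{DPS}, in the least possible dimension. We obtain it as a special case of a realization theorem.

\begin{MainTheorem}\label{ThB}
Let $S$ be a minimal homeomorphism of a Cantor set $Z$. There exist a nondegenerate tree-like continuum $X$, a minimal homeomorphism $T$ of $X$, an $S$-invariant Borel set $Z_0\subset Z$ and a Borel injection $\Phi\colon Z_0\to X$ such that:
\begin{enumerate}[(a)]
\item $\mu(Z_0)=1$ for every $\mu\in\cM(S)$, and $\Phi\circ S=T\circ\Phi$ on $Z_0$.
\item The map $\mu\mapsto\Phi_*\mu$ is an affine homeomorphism from $\cM(S)$ onto $\cM(T)$.
\end{enumerate}
\end{MainTheorem}

By the Jewett--Krieger Theorem \cite{Jew,Kr1,HR}, every ergodic automorphism of a nonatomic Lebesgue probability space is isomorphic to a strictly ergodic homeomorphism of the Cantor set. By \cite{Do}, every nonempty metrizable Choquet simplex is affinely homeomorphic to $\cM(S)$ for some minimal Cantor system. These two facts, Theorem~\ref{ThB} and the variational principle give the following.

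\begin{MainCorollary}
Every ergodic automorphism of a nonatomic Lebesgue probability space is isomorphic to a strictly ergodic homeomorphism of a tree-like continuum. Minimal homeomorphisms of nondegenerate tree-like continua realize every topological entropy in $[0,\infty]$, and every nonempty metrizable Choquet simplex as their set of invariant measures.
\end{MainCorollary}

Our approach has features in common with the construction, by Alsed\`a, Ma\~nosas and Morales \cite{AMM}, of a quasiperiodically forced interval map without invariant curves. Their invariant continuum is held together by arcs which are inserted along an orbit and shrink in both directions of time. The dynamics is a limit of local changes, made in boxes with \emph{wings} that absorb the effect of each change. Arcs inserted along an orbit are also the basis of \cite{DST}. We insert such arcs into a shift of colourings of $\Z$: each arc changes the colour of one site, and the nearby sites act as its wings. The new point is that the wings allow us to prescribe the homotopy class of a path at all times simultaneously. This lets us unwind every loop of a given scale while keeping both the dynamics and the connectedness.

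Several other ingredients are known. Lemma~\ref{wings} is the usual recolouring argument for graphs of bounded degree (see \cite{Jer}). Markers and block replacement come from symbolic dynamics \cite{Kr1,Kr2}. Tree-like continua were characterized through inessential maps to graphs in \cite{CC}. Shift spaces over a continuum in which nearby coordinates are kept apart were used, for another purpose, in \cite{TTY}. We do not use the examples of Bellamy and Minc.

The paper is arranged as follows. Section~\ref{prelim} contains the combinatorics of colourings. In Section~\ref{shiftspace} we add arcs to the shift of colourings to make it connected. In Section~\ref{threads} we lift colourings to a universal cover, and in Section~\ref{auxiliary} we define two auxiliary maps, one for minimality and one for unwinding loops. In Section~\ref{limit} we state the inductive step and deduce Theorems~\ref{ThA} and~\ref{ThB} from it. The proof of the inductive step is postponed to Section~\ref{proofstep}.

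\section{Definitions and preliminary results}\label{prelim}

This section introduces the graphs of colourings and shows how to extend and glue paths in them.

Integers will often be called \emph{sites}. An \emph{interval} of sites is a nonempty set of consecutive integers, finite or not. The \emph{length} of $[a,b]$ is $b-a$. A \emph{path} in a graph is a finite sequence of vertices in which consecutive terms are equal or adjacent. We write $\alpha\beta$ for $\alpha$ followed by $\beta$, $\alpha^{-1}$ for the reversed path, and $\alpha\simeq\beta$ for homotopy with fixed endpoints.

\begin{definition}[Colourings]
A \emph{palette} is a pair $(n,C)$, where $n\ge1$ and $C$ is a finite set of at least $2n+2$ \emph{colours}. A \emph{colouring} of a set $A\subset\Z$ is a map $v\colon A\to C$ such that
\[
 v_i\ne v_j\quad\text{whenever } i,j\in A\text{ and }0<\abs{i-j}\le n.
\]
A \emph{word} is a colouring of a finite interval, up to translation.

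For an interval $I$, the graph $G_I$ has the colourings of $I$ as its vertices. Two of them are adjacent when they differ at exactly one site.
\end{definition}

If $J\subset I$, restriction sends each path $\alpha$ in $G_I$ to a path $\alpha|_J$ in $G_J$, and it preserves homotopy. The sites outside $J$ at distance at most $n$ from $J$ form the \emph{wings} of $J$.

\begin{lemma}\label{wings}
Every palette has the following properties.
\begin{enumerate}[(a)]
\item A colouring of a subset of $\Z$ extends to a colouring of $\Z$. An edge of $G_I$ is the restriction of an edge of $G_\Z$.
\item Let $J\subset I$ be intervals, $v$ a colouring of $I$, and $\alpha$ a path in $G_J$ starting at $v|_J$. There is a path in $G_I$ which starts at $v$, restricts to $\alpha$ up to repetitions, and changes only sites in $J$ and its wings.
\item If $I$ is finite, then $G_I$ is connected.
\end{enumerate}
\end{lemma}

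\begin{proof}
For (a), colour the remaining sites one at a time. Each has at most $2n$ forbidden colours. When we extend both ends of an edge in the same way, it has at most $2n+1$.

For (b) it suffices to treat one step, which gives a site $i\in J$ the colour $a$. Consider the sites $j\in I\setminus J$ with $\abs{i-j}\le n$ that currently have colour $a$. Give each of them in turn a colour different from $a$ and from the colours of the at most $2n$ other sites within distance $n$ of it. Then give $i$ the colour $a$.

We prove (c) by induction, the case of one site being clear. Let $J$ be $I$ without its last site, and let $v,w$ be colourings of $I$. Join $v|_J$ to $w|_J$ in $G_J$ and apply (b). The resulting path ends at a colouring equal or adjacent to $w$.
\end{proof}

The next lemma is the basis of the whole construction. It says that two paths can be glued as soon as they agree \emph{up to homotopy} on their common sites.

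\begin{lemma}\label{gluing}
Let $A,B$ be intervals such that $D=A\cap B$ is finite and has at least $n$ sites, $A\setminus D$ lies to the left of $D$, and $B\setminus D$ lies to its right. Let $\alpha$ and $\beta$ be paths in $G_A$ and $G_B$ with $\alpha|_D\simeq\beta|_D$. Then there is a path $\gamma$ in $G_{A\cup B}$ with $\gamma|_A\simeq\alpha$ and $\gamma|_B\simeq\beta$.
\end{lemma}

\begin{proof}
The sets $A\setminus D$ and $B\setminus D$ are more than $n$ apart. Hence colourings of $A$ and $B$ that agree on $D$ combine into a colouring of $A\cup B$. Combine the initial vertices of $\alpha$ and $\beta$ in this way. Starting there, extend $\alpha$ to a path $\gamma_1$ in $G_{A\cup B}$ by Lemma~\ref{wings}(b). Let $v$ be the last vertex of $\gamma_1$, and set
\[
 \beta'=(\gamma_1|_B)^{-1}\beta=(b_0,\dots,b_m).
\]
Then $\beta'|_D$ is a null-homotopic loop at $v|_D$.

Let $U$ be the universal cover of $G_D$, rooted at a vertex over $v|_D$. We define a map $s$ from the tree $U$ to $G_A$, sending vertices to vertices and edges to paths. Send the root to $v|_A$. If $s(t)$ is defined and $tt'$ is an edge pointing away from the root, use Lemma~\ref{wings}(b) to extend the projection of $tt'$ to a path in $G_A$ starting at $s(t)$. This path is the image of $tt'$, and its last vertex is $s(t')$.

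The loop $\beta'|_D$ lifts to a closed path $(t_0,\dots,t_m)$ at the root of $U$. Let $v^k$ be the combination of $s(t_k)$ and $b_k$, so that $v^0=v$. If $t_k=t_{k+1}$, then $v^k$ and $v^{k+1}$ are equal or adjacent. Otherwise $b_k$ and $b_{k+1}$ agree on $B\setminus D$. In that case we join $v^k$ to $v^{k+1}$ by following $s(t_kt_{k+1})$ on $A$ and keeping $B\setminus D$ fixed. Every intermediate term restricts to $b_k$ or $b_{k+1}$ on $B$, so it is a colouring.

We obtain a path $\gamma_2$ from $v$ with $\gamma_2|_B\simeq\beta'$. The path $\gamma_2|_A$ is the image under $s$ of a closed path in a tree, so it is null-homotopic. Take $\gamma=\gamma_1\gamma_2$.
\end{proof}

Let $V=V(n,C)\subset C^\Z$ be the set of colourings of $\Z$, with the product topology. The shift on any space of sequences is denoted by $\sigma$, so that $(\sigma x)_i=x_{i+1}$.

\begin{lemma}\label{markers}
The system $(V,\sigma)$ has the following properties.
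\begin{enumerate}[(a)]
\item $V$ is a Cantor set, and every minimal subset of $V$ is nowhere dense.
\item One can assign to each $v\in V$ a set of \emph{markers} $\Mk(v)\subset\Z$, unbounded in both directions, so that consecutive markers are at a distance in $[n+1,2n+1]$, $\Mk(\sigma v)=\Mk(v)-1$, and the set $\{v: 0\in\Mk(v)\}$ is clopen.
\end{enumerate}
\end{lemma}

\begin{proof}
Any single site of a colouring can be recoloured, so $V$ has no isolated points. By Lemma~\ref{wings}(a), any two words placed more than $n$ apart occur in some point of $V$. Thus $\sigma$ is topologically transitive, and every proper closed invariant set is nowhere dense. Since $V$ contains a point of period $n+1$, it is not minimal. This proves (a).

For (b), go through the colours in a fixed order. At the turn of the colour $a$, mark all sites of colour $a$ that have no earlier marker within distance $n$. In the end distinct markers are more than $n$ apart, and every site is within distance $n$ of a marker. Whether $0$ is marked depends only on the sites within distance $n\abs{C}$ of it.
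\end{proof}

\section{Construction of a connected shift space}\label{shiftspace}

We now insert an arc for every edge of $G_\Z$. Several arcs may be traversed at once, provided that their sites are far apart.

Let $\Delta$ be the complete graph on $C$, regarded as a metric space with edges of length one. Its diameter is at most $2$. The \emph{carrier} of a vertex $a$ of $\Delta$ is $\{a\}$, and the carrier of an interior point of an edge is the set of the two endpoints of that edge. On $\Delta^\Z$ we use the metric
\[
 d(x,y)=\max_{i\in\Z}2^{-\abs{i}}d(x_i,y_i).
\]
For a finite interval $I$ we give $\Delta^I$ the maximum metric, and write $\pi_I$ for the projection to $\Delta^I$. We regard $G_I$, with its edges, as a subset of $\Delta^I$.

\begin{definition}[Recolouring space]\label{defW}
A site $i$ is \emph{moving} for $x\in\Delta^\Z$ if $x_i\notin C$. Given $\nu\ge n$, the \emph{recolouring space} $W=W(n,C,\nu)$ consists of the points $x\in\Delta^\Z$ such that:
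\begin{enumerate}[(i)]
\item distinct moving sites are more than $\nu$ apart;
\item $x_i$ and $x_j$ have disjoint carriers whenever $0<\abs{i-j}\le n$.
\end{enumerate}
To \emph{round} a moving site is to replace its coordinate by an element of its carrier. A \emph{rounding} of $x\in W$ is a point of $V$ obtained by rounding all its moving sites.
\end{definition}

\begin{remark}\label{shrink}
The space $W$ contains $V$ and every edge of $G_\Z$. The $k$-th iterate of an edge at the site $0$ has diameter $2^{-\abs{k}}$, so these arcs shrink in both directions of time. Increasing $\nu$ makes $W$ smaller and does not change $V$.
\end{remark}

\begin{lemma}\label{Wcont}
The space $W$ is a continuum, $\sigma(W)=W$, and $\sigma$ has no fixed point in $W$. If $I$ has length at most $\nu$, then $\pi_I(W)=G_I$.
\end{lemma}

\begin{proof}
The failure of (i) or (ii) is an open condition, so $W$ is compact. Invariance is clear, and (ii) gives $x_0\ne x_1$ for every $x\in W$. The last assertion follows from (i), (ii) and Lemma~\ref{wings}(a).

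Fix $v\in V$. By Lemma~\ref{wings}(b,c), the points of $V$ that can be joined to $v$ in $G_\Z$ are dense in $V$. Hence $V$ lies in one component of $W$. Every $x\in W$ is joined to a rounding of $x$ by sliding all its moving coordinates along their edges, and this path stays in $W$. So $W$ is connected.
\end{proof}

\section{Threads in the universal cover}\label{threads}

Fix a palette $(n,C)$ and an integer $K\ge n$, and set $I=[0,K]$ and $G=G_I$. We want to lift all the words $\pi_I\sigma^kv$ of a colouring $v$ to the universal cover of $G$ in a coherent way.

For a vertex or path $\alpha$ of $G$, let $\lf(\alpha)$ be its restriction to $[0,K-1]$. Let $\rt(\alpha)$ be its restriction to $[1,K]$, translated to $[0,K-1]$. Fix a vertex $o$ of $G$ and a path $h$ from $\rt(o)$ to $\lf(o)$ in $G_{[0,K-1]}$. Let $\Pi\colon\widetilde G\to G$ be the universal cover. Its vertices are the homotopy classes of paths starting at $o$, and $\tilde o$ denotes the trivial class.

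\begin{definition}[Thread]
A \emph{thread} over an interval $A$ is a sequence $\lambda=(\lambda_k)_{k\in A}$ of vertices of $\widetilde G$ such that
\begin{equation}\label{threadeq}
 \rt(\lambda_k)\simeq h\,\lf(\lambda_{k+1})\quad\text{whenever }k,k+1\in A.
\end{equation}
By \eqref{threadeq}, the words $\Pi(\lambda_k)$, placed on the intervals $k+I$, agree where they overlap. Since $K\ge n$, they form a colouring of $A+I$, which we denote by $\col\lambda$.
\end{definition}

Let $\gamma$ be a path of colourings of an interval that contains $k+I$. We write $\gamma^{(k)}$ for the path in $G$ obtained by restricting $\gamma$ to $k+I$ and translating. We have $\rt(\gamma^{(k)})=\lf(\gamma^{(k+1)})$. So, if $\gamma$ starts at $\col\lambda$, then
\[
 \lambda\cdot\gamma:=\bigl(\lambda_k\gamma^{(k)}\bigr)_{k\in A}
\]
is again a thread. Its colouring is the last vertex of $\gamma$.

The first lemma provides a supply of finite threads.

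\begin{lemma}\label{supply}
Set $m_0=K+n+1$.
\begin{enumerate}[(a)]
\item If $a\le b$, every colouring of $[a,b+K]$ is the colouring of a thread over $[a,b]$.
\item If $m\ge m_0$, there is a thread over $[0,m]$ with any prescribed first and last terms.
\item For every word $u$ there is $N\ge1$ with the following property. If $m>2N$ and $w$ is a colouring of $[0,m]$, there is a thread $\lambda$ over $[0,m]$ such that $\lambda_0=\lambda_m=\tilde o$, the word $u$ occurs in $\col\lambda$ within $[0,N]$, and $\col\lambda=w$ on $[N,m-N]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $\lambda_k$, the path $h^{-1}\rt(\lambda_k)$ starts at $\lf(o)$. By Lemma~\ref{wings}(b) it extends to a path $\lambda_{k+1}$ in $G$ starting at $o$, and then \eqref{threadeq} holds. Thus over any finite interval there is a thread with any prescribed first term.

For (a), take any thread $\lambda$ over $[a,b]$ and a path $\gamma$ from $\col\lambda$ to the given colouring. Then $\lambda\cdot\gamma$ is as required.

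For (b), take a thread $\lambda$ over $[0,m]$ with the prescribed first term, and let $\beta$ be the prescribed last term. Place the path $\lambda_m^{-1}\beta$ on $m+I$, and extend it by Lemma~\ref{wings}(b) to a path $\gamma$ starting at $\col\lambda$. Since $m-n>K$, the path $\gamma^{(0)}$ is constant. So $\lambda\cdot\gamma$ has both prescribed terms.

For (c), lengthen $u$ if necessary and place it on $[m_0,m_0+t+K]$ for some $t\ge0$. Set $N=2m_0+t$. By (a), there are a thread over $[m_0,m_0+t]$ with colouring $u$ and a thread over $[N,m-N]$ with colouring $w|_{[N,m-N+K]}$. Use (b) over the intervals $[0,m_0]$, $[m_0+t,N]$ and $[m-N,m]$ to join them to each other and to $\tilde o$.
\end{proof}

The second lemma says that every local change of a thread is produced by a path of colourings.

\begin{lemma}\label{connect}
Let $\lambda,\lambda'$ be threads over $\Z$ which differ in finitely many terms. Then $\lambda'=\lambda\cdot\gamma$ for some path $\gamma$ in $G_\Z$.
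\end{lemma}

\begin{proof}
Let $\alpha_k$ be a path in the class $\lambda_k^{-1}\lambda'_k$. By \eqref{threadeq},
\[
 \rt(\alpha_k)\simeq\lf(\lambda_{k+1})^{-1}h^{-1}h\,\lf(\lambda'_{k+1})\simeq\lf(\alpha_{k+1}).
\]
Choose $a<b$ such that $\lambda_k=\lambda'_k$ for $k\le a$ and for $k\ge b$. For $j=a,\dots,b$ we construct a path $\gamma_j$ of colourings of $(-\infty,j+K]$ with $\gamma_j^{(k)}\simeq\alpha_k$ for all $k\le j$.

Let $\gamma_a$ be the constant path at the restriction of $\col\lambda$. Given $\gamma_{j-1}$, place $\alpha_j$ on $j+I$. By the displayed formula, these two paths have homotopic restrictions to their $K$ common sites. Lemma~\ref{gluing} gives $\gamma_j$.

Finally, $\gamma_b^{(b)}$ is a null-homotopic loop. So Lemma~\ref{gluing} glues $\gamma_b$ to the constant path at $(\col\lambda)|_{[b,\infty)}$. The resulting path $\gamma$ satisfies $\gamma^{(k)}\simeq\alpha_k$ for every $k\in\Z$.
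\end{proof}

\section{Two auxiliary maps between recolouring spaces}\label{auxiliary}

In this section $W=W(n,C,\nu)$, $n\le K\le\nu$, and we keep the notation of Section~\ref{threads}. An \emph{equivariant map} is a continuous map that intertwines the dynamics. A set is \emph{$\eta$-dense} if every point is at distance less than $\eta$ from it.

The first map pushes certain colourings into the inserted arcs. Without it, the sets $V$ would survive in the limit as a proper closed invariant set.

\begin{proposition}\label{push}
Let $\Sigma\subset V$ be a minimal set and let $\eta>0$. There are $L\ge1$, a word $u$, and an equivariant map $q\colon W\to W$ homotopic to the identity such that, for every $x\in W$:
\begin{enumerate}[(a)]
\item If $u$ occurs in $x$ within $[0,\infty)$, then $\{\pi_I\sigma^kq(x):k\ge0\}$ is $\eta$-dense in $G$.
\item If $x$ agrees with a point of $\Sigma$ on $[j-2L,j+2L]$, then $q(x)_j=x_j$.
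\end{enumerate}
\end{proposition}

\begin{proof}
Choose an $\eta$-dense set $\{y^1,\dots,y^r\}$ in $G$. Each $y^s$ lies on an edge. So it is obtained from a vertex $b^s$ by moving the coordinate at some site $i_s\in I$ a distance $t_s\in[0,1]$ towards some colour $a_s$.

Consider the points of $V$ that extend $b^s$ and remain colourings when the site $i_s$ is given the colour $a_s$. They form an open set, which is nonempty by Lemma~\ref{wings}(a). By Lemma~\ref{markers}(a), uncountably many of them lie outside $\Sigma$. We can therefore choose such points $v^1,\dots,v^r\notin\Sigma$ which are not periodic and lie on distinct orbits. Take $L\ge K+\nu$ so large that the words $u^s=v^s|_{[-L,L]}$ satisfy:
\begin{enumerate}[(1)]
\item no $u^s$ occurs in a point of $\Sigma$;
\item if $u^s$ and $u^{s'}$ occur in one sequence with centres $j$ and $j'$, and $\abs{j-j'}\le K+\nu$, then $j=j'$ and $s=s'$.
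\end{enumerate}
Condition (2) can be met because $\sigma^kv^s\ne v^{s'}$ unless $k=0$ and $s=s'$. Let $u$ be a word that contains every $u^s$.

Let $\kappa\colon\Delta\to\Delta$ collapse the outer thirds of each edge to its endpoints and stretch the middle third affinely over the edge. Apply $\kappa$ to sequences coordinatewise. Neither $\kappa$ nor its linear homotopy to the identity enlarges any carrier. Hence $\kappa\colon W\to W$ is homotopic to the identity. Set
\[
 \chi_s(x)=\max\Bigl\{0,\;1-3\max_{\abs{k}\le L}d(x_k,v^s_k)\Bigr\}.
\]
If $\chi_s(\sigma^jx)>0$, then $u^s$ occurs in $\kappa(x)$ with centre $j$. Define $q(x)$ from $\kappa(x)$ as follows: for each such pair $(s,j)$, move the coordinate at $j+i_s$ a distance $t_s\chi_s(\sigma^jx)$ towards $a_s$.

By (2), the sites so moved are more than $\nu$ apart. Since $L\ge K+\nu$, they are also more than $\nu$ away from the moving sites of $\kappa(x)$. The choice of $v^s$ ensures Definition~\ref{defW}(ii). Thus $q(x)\in W$. The map $q$ commutes with $\sigma$, and it is continuous because each displacement tends to zero with $\chi_s$. Scaling all the $t_s$ down to zero gives a homotopy from $q$ to $\kappa$.

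If $u^s$ occurs in $x$ with centre $k$, then $k+i_s$ is the only site of $k+I$ that can be moved, and $\pi_I\sigma^kq(x)=y^s$. This proves (a). Under the hypothesis of (b) we have $\kappa(x)=x$ on $[j-2L,j+2L]$, and (1) shows that the site $j$ is not moved.
\end{proof}

The second map extends a coding by threads from a Cantor set to a recolouring space. Primes will indicate objects associated with a second palette $(n',C')$.

\begin{proposition}\label{extend}
Suppose that a thread $\Lambda(v)$ over $\Z$ is given for each $v\in V'$. Assume that $\Lambda(v)_k=\Lambda(\sigma^kv)_0$ for all $k$, and that $\Lambda(v)_0$ depends only on $v|_{[-R_0,R_0]}$. Then there is $R$ such that, for every $\nu'\ge\max\{n',2(R+\nu)\}$, there is an equivariant map $f\colon W(n',C',\nu')\to W$ with the following properties.
\begin{enumerate}[(a)]
\item The map $\pi_I\circ f$ to $G$ is null-homotopic.
\item If $v$ is a rounding of $x$, and $x$ has no moving site within distance $R$ of $j$, then $f(x)_j=(\col\Lambda(v))_j$.
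\end{enumerate}
\end{proposition}

\begin{proof}
We first choose a path for each edge of $G'_\Z$. Order $C'$. Let $E$ be the compact zero-dimensional set of pairs $e=(v,v^*)$ in $V'\times V'$ that differ exactly at the site $0$, with $v_0<v^*_0$. The threads $\Lambda(v)$ and $\Lambda(v^*)$ agree outside $[-R_0,R_0]$. By Lemma~\ref{connect} there is a path $\gamma_e$ in $G_\Z$ with
\begin{equation}\label{edgeeq}
 \Lambda(v^*)=\Lambda(v)\cdot\gamma_e.
\end{equation}
Record $\gamma_e$ as a finite list of instructions of the form ``give the site $i$ the colour $a$''.

We claim that the same list serves for all $\bar e=(\bar v,\bar v^*)$ near $e$. Suppose that it involves only sites in $[-r,r]$, where $r\ge R_0$. If $\bar e$ is close enough to $e$, then
\[
 \Lambda(\bar v)_k=\Lambda(v)_k\quad\text{and}\quad\Lambda(\bar v^*)_k=\Lambda(v^*)_k\qquad\text{for }\abs{k}\le r+K.
\]
In particular $\col\Lambda(\bar v)=\col\Lambda(v)$ on $[-r-K,r+2K]$. Since $n\le K$, the list applied to $\col\Lambda(\bar v)$ gives a path of colourings $\bar\gamma$, and $\bar\gamma^{(k)}=\gamma_e^{(k)}$ for $\abs{k}\le r+K$. For the other values of $k$, the path $\bar\gamma^{(k)}$ is constant and $\Lambda(\bar v)_k=\Lambda(\bar v^*)_k$. So \eqref{edgeeq} holds for $\bar e$ and $\bar\gamma$, as claimed.

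By compactness, we may therefore choose the lists so that, for some $R_1\ge R_0$, they involve only sites in $[-R_1,R_1]$ and depend only on $e|_{[-R_1,R_1]}$. Parametrize each $\gamma_e$ by $t\in[0,1]$, giving equal time to its steps. Set $R=2R_1+K$ and $J=[-R,R]$.

Next we define the map on the set $Y\subset(\Delta')^\Z$ of points that lie on a vertex or an edge of $G'_\Z$. At the same time we define a lift. For $v\in V'$ set
\[
 g(v)=\col\Lambda(v)\in W,\qquad\tilde g(v)=\Lambda(v)_0\in\widetilde G.
\]
For $e=(v,v^*)\in E$, let $y_e(t)$ run linearly along the edge from $v$ to $v^*$. Set $g(\sigma^ky_e(t))=\sigma^k\gamma_e(t)$. Let $t\mapsto\tilde g(\sigma^ky_e(t))$ be the lift of $\gamma_e^{(k)}$ that starts at $\Lambda(v)_k$. By \eqref{edgeeq}, these definitions agree with the previous ones at $t=0$ and $t=1$. We have
\[
 g\circ\sigma=\sigma\circ g\qquad\text{and}\qquad\Pi\circ\tilde g=\pi_I\circ g.
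\]

The point $\tilde g(y)$ depends only on $\pi_Jy$. Indeed, suppose first that $y$ has no moving site in $[-R_1-K,R_1+K]$. Then no instruction affects $I$, and $\tilde g(y)$ is given by $y|_{[-R_0,R_0]}$ through the rule that defines $\Lambda$. Otherwise $y=\sigma^ky_e(t)$ with $0<t<1$ and $\abs{k}\le R_1+K$. In this case $\pi_Jy$ determines $k$, $t$, the list of $e$ and the vertex $\Lambda(v)_k$, and these determine $\tilde g(y)$.

Hence $\tilde g=F\circ\pi_J$ for some map $F\colon G'_J\to\widetilde G$. By Lemma~\ref{wings}(a), $F$ is defined and continuous on each closed edge of the finite graph $G'_J$. So it is continuous.

Finally, for $x\in W(n',C',\nu')$ define
\[
 f(x)_j=\bigl(\Pi F(\pi_J\sigma^jx)\bigr)_0.
\]
This gives a continuous map to $\Delta^\Z$ that commutes with $\sigma$. Given $j$, the point $x$ has at most one moving site in $[j-R-\nu,j+R+\nu]$. Rounding its moving sites outside this interval gives a point $y\in Y$, and $f(x)=g(y)$ on $[j-\nu,j+\nu]$. The conditions defining $W$ involve only pairs of sites at distance at most $\nu$, so $f(x)\in W$. Taking $j=0$ we also get $\pi_I\circ f=\Pi\circ F\circ\pi_J$. This proves (a), since $\widetilde G$ is contractible. Under the hypothesis of (b) we have $\pi_J\sigma^jx=\pi_J\sigma^jv$, so $f(x)_j=g(v)_j$.
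\end{proof}

\section{An inverse sequence of recolouring spaces. Proof of Theorems~\ref{ThA} and~\ref{ThB}}\label{limit}

From now on $S$ is a minimal homeomorphism of a Cantor set $Z$, on which we fix a metric. Since $S$ has no periodic points, for each $n$ every sufficiently fine clopen partition $C$ of $Z$ has at least $2n+2$ cells, each disjoint from its first $n$ images. Sending a point to its itinerary in $C$ then gives an equivariant map $Z\to V(n,C)$.

The next proposition is the inductive step. It is proved in Section~\ref{proofstep}.

\begin{proposition}\label{step}
Let $W=W(n,C,\nu)$, let $I$ be an interval whose length lies in $[n,\nu]$, let $\varphi\colon Z\to V$ be equivariant, and let $0<\eta<1$. There are a recolouring space $W'=W(n',C',\nu')$ and equivariant maps $p\colon W'\to W$ and $\varphi'\colon Z\to V'$ with the following properties.
\begin{enumerate}[(a)]
\item The map $\pi_I\circ p\colon W'\to G_I$ is null-homotopic.
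\item For every $x\in W'$, the set $\{\pi_I\sigma^kp(x):k\ge0\}$ is $\eta$-dense in $G_I$.
\item If $\varphi'(z)_0=\varphi'(\bar z)_0$, then $d(z,\bar z)<\eta$.
\item For every $\mu\in\cM(S)$ we have $\mu\{z:\pi_Ip\varphi'(z)\ne\pi_I\varphi(z)\}\le\eta$.
\item For every $\xi\in\cM(\sigma|_{W'})$ there is $\mu\in\cM(S)$ such that
\[
 \sum_b\bigl\lvert\xi\{\pi_Ip=b\}-\mu\{\pi_I\varphi=b\}\bigr\rvert\le\eta,
\]
where $b$ runs over the vertices of $G_I$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{ThA} and~\ref{ThB}]
It is enough to prove Theorem~\ref{ThB}. We construct recolouring spaces $W_j=W(n_j,C_j,\nu_j)$ and equivariant maps
\[
 \varphi_j\colon Z\to V(n_j,C_j),\qquad p_j\colon W_{j+1}\to W_j\qquad(j\ge1).
\]
For $i\le j$, let $p_{ij}\colon W_j\to W_i$ be the composition of these bonding maps, with $p_{jj}$ the identity.

Start with $n_1=\nu_1=1$ and any itinerary map $\varphi_1$ as above. Suppose that $W_j$ and $\varphi_j$ are defined. By uniform continuity, there are an interval $I_j=[-k_j,k_j]$ with $k_j\ge n_j$ and a number $0<\eta_j\le2^{-j}$ such that, for $x,y\in W_j$,
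\begin{equation}\label{fine}
 d(\pi_{I_j}x,\pi_{I_j}y)\le\eta_j\quad\Longrightarrow\quad d(p_{ij}x,p_{ij}y)\le2^{-j}\text{ for all }i\le j.
\end{equation}
Increase $\nu_j$, if necessary, so that $\nu_j\ge2k_j$. By Remark~\ref{shrink} this only restricts the maps already defined on $W_j$, so all their properties persist. Now apply Proposition~\ref{step} to $W_j$, $I_j$, $\varphi_j$ and $\eta_j$ to obtain $W_{j+1}$, $p_j$ and $\varphi_{j+1}$.

Let $X$ be the inverse limit of the spaces $W_j$, with projections $P_j\colon X\to W_j$ and metric $d(x,y)=\max_j2^{-j}d(P_jx,P_jy)$. Let $T$ be the homeomorphism induced by the shifts. By Lemma~\ref{Wcont}, $X$ is a continuum and $T$ has no fixed point. In particular $X$ is nondegenerate. Set $\psi_j=\pi_{I_j}\circ P_j$, which maps $X$ to the graph of colourings of $I_j$ for the palette $(n_j,C_j)$. By \eqref{fine},
\begin{equation}\label{finelimit}
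 d(\psi_jx,\psi_jy)\le\eta_j\quad\Longrightarrow\quad d(x,y)\le2^{-j}.
\end{equation}

\smallskip\noindent\emph{The continuum $X$ is tree-like.}
By Proposition~\ref{step}(a), the map $\psi_j=\pi_{I_j}p_jP_{j+1}$ is null-homotopic. By the homotopy lifting property, it lifts to the universal cover of its target graph. The lift has compact image, which is therefore contained in a finite tree. By \eqref{finelimit}, its fibres have diameter at most $2^{-j}$.

\smallskip\noindent\emph{The map $T$ is minimal.}
Let $x,y\in X$ and $j\ge1$. Proposition~\ref{step}(b), applied to $P_{j+1}x$, gives $k\ge0$ with $d(\psi_jT^kx,\psi_jy)<\eta_j$. Then $d(T^kx,y)\le2^{-j}$ by \eqref{finelimit}.

\smallskip\noindent\emph{The map $\Phi$.}
Set
\[
 B_j=\{z\in Z:\pi_{I_j}p_j\varphi_{j+1}(z)\ne\pi_{I_j}\varphi_j(z)\}.
\]
By Proposition~\ref{step}(d), $\mu(B_j)\le2^{-j}$ for every $\mu\in\cM(S)$. Let $Z_0$ be the set of points $z$ such that each $S^kz$, $k\in\Z$, lies in only finitely many of the sets $B_j$. This is an invariant Borel set. By the Borel--Cantelli Lemma it has full measure for every $\mu\in\cM(S)$.

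If $z\notin B_j$ and $i\le j$, then \eqref{fine} gives
\begin{equation}\label{cauchy}
 d\bigl(p_{i,j+1}\varphi_{j+1}(z),\,p_{ij}\varphi_j(z)\bigr)\le2^{-j}.
\end{equation}
So the limit $\Phi_i(z)=\lim_jp_{ij}\varphi_j(z)$ exists for $z\in Z_0$, and $p_i\Phi_{i+1}=\Phi_i$. These limits define a Borel map $\Phi\colon Z_0\to X$ with $\Phi\circ S=T\circ\Phi$.

For $z\in Z_0$ and all large $i$, summing \eqref{cauchy} gives $d(\Phi_i(z),\varphi_i(z))\le2^{1-i}$. Hence, if $\Phi(z)=\Phi(\bar z)$, the colourings $\varphi_i(z)$ and $\varphi_i(\bar z)$ agree at the site $0$ for all large $i$. By Proposition~\ref{step}(c), $z=\bar z$. Thus $\Phi$ is a Borel injection. It follows that $\Phi_*\colon\cM(S)\to\cM(T)$ is injective, and it is clearly affine.

\smallskip\noindent\emph{The map $\Phi_*$ is continuous and onto.}
The functions $g\circ P_i$, with $i\ge1$ and $g$ continuous on $W_i$, are dense in $C(X)$. Fix one of them, and let $\omega$ be the modulus of continuity of $g$. For $j\ge i$, the set $\bigcup_{l\ge j}B_l$ has measure at most $2^{1-j}$. So \eqref{cauchy} gives, for every $\mu\in\cM(S)$,
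\begin{equation}\label{unif}
 \Bigl\lvert\int g\Phi_i\,d\mu-\int gp_{ij}\varphi_j\,d\mu\Bigr\rvert\le\omega(2^{1-j})+2^{2-j}\norm{g}_\infty.
\end{equation}
Hence $\mu\mapsto\int g\Phi_i\,d\mu$ is a uniform limit of continuous functions, and $\Phi_*$ is continuous.

Now let $\xi\in\cM(T)$. Let $\mu_j$ be the measure given by Proposition~\ref{step}(e) for $(P_{j+1})_*\xi$. By \eqref{fine}, the function $gp_{ij}$ varies by at most $\omega(2^{-j})$ on each fibre of $\pi_{I_j}$. Also, the set where $\psi_j$ is not a vertex has $\xi$-measure at most $\eta_j$. Therefore
\[
 \Bigl\lvert\int gP_i\,d\xi-\int gp_{ij}\varphi_j\,d\mu_j\Bigr\rvert\le2\omega(2^{-j})+2\eta_j\norm{g}_\infty.
\]
Together with \eqref{unif}, this shows that $\Phi_*\mu_j\to\xi$. The image of $\Phi_*$ is compact, so it contains $\xi$. Thus $\Phi_*$ is a continuous bijection between compact metrizable spaces, and hence a homeomorphism.
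\end{proof}

\section{Proof of Proposition~\ref{step}}\label{proofstep}

The map $p$ will be the composition of the two maps of Section~\ref{auxiliary}. The statement is not affected by translating $I$, so we assume that $I=[0,K]$.

\smallskip\noindent\emph{Choice of the constants.}
Apply Proposition~\ref{push} to $\Sigma=\varphi(Z)$ and $\eta$ to obtain $L$, $u$ and $q$. Let $N$ be given by Lemma~\ref{supply}(c) for the word $u$, and set $N'=N+K+2L$.

The \emph{frequency vector} of a finite sequence of points of $G_I$ records, for each vertex $b$, the proportion of terms equal to $b$. We compare such vectors in the $\ell^1$ norm. The set
\[
 \cP=\bigl\{(\mu\{\pi_I\varphi=b\})_b:\mu\in\cM(S)\bigr\}
\]
is compact and convex. There is $m_1$ such that, for all $z\in Z$ and $m\ge m_1$, the frequency vector of $(\pi_I\varphi(S^kz))_{0\le k<m}$ is within $\eta/2$ of $\cP$. Indeed, the sets $\{\pi_I\varphi=b\}$ are clopen, and every limit of empirical measures along longer and longer orbit segments is invariant. Choose $n'$ with
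\[
 n'>2N'+m_1\qquad\text{and}\qquad 2N'/n'<\eta/10.
\]

\smallskip\noindent\emph{Definition of $\varphi'$ and $p$.}
Let $C'$ be a clopen partition of $Z$ into at least $2n'+2$ nonempty cells of diameter less than $\eta$, each disjoint from its first $n'$ images. We take it so fine that $\varphi(z)|_{[0,2n'+1]}$ is a constant colouring $w^a$ on each cell $a\in C'$. Let $\varphi'\colon Z\to V'=V(n',C')$ be the itinerary map. Then (c) holds.

For $a\in C'$ and $m\in[n'+1,2n'+1]$, let $\Theta(a,m)$ be a thread over $[0,m]$ given by Lemma~\ref{supply}(c) for the colouring $w^a|_{[0,m]}$. Given $v\in V'$ and consecutive markers $i<i^+$ in $\Mk(v)$, set
\[
 \Lambda(v)_{i+k}=\Theta(v_i,i^+-i)_k\qquad(0\le k\le i^+-i).
\]
All the threads $\Theta(a,m)$ begin and end with $\tilde o$, so $\Lambda(v)$ is a well-defined thread over $\Z$. By Lemma~\ref{markers}(b), $\Lambda$ satisfies the hypotheses of Proposition~\ref{extend}. Let $R$ be the number given there, and choose $\nu'\ge\max\{n',2(R+\nu)\}$ with
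\[
 (2R+4n'+1)/\nu'<\eta/10.
\]
Let $f$ be the corresponding map from $W'=W(n',C',\nu')$ to $W$, and set
\[
 p=q\circ f.
\]
Since $q$ is homotopic to the identity, (a) follows from Proposition~\ref{extend}(a).

\smallskip\noindent\emph{The block structure of $p(x)$.}
Let $x\in W'$ and fix a rounding $v$ of $x$. The markers of $v$ divide $\Z$ into \emph{blocks} $[i,i^+)$. Call a block \emph{clean} if it is more than $R$ away from every moving site of $x$. Its \emph{core} is $[i+N',i^+-N')$, which has more than $m_1$ sites.

By Proposition~\ref{extend}(b), $f(x)=\col\Lambda(v)$ on every clean block $[i,i^+)$. So $u$ occurs in $f(x)$ within this block. Moreover, for every point $z$ of the cell $v_i$, the sequence $f(x)$ agrees with $\varphi(S^{-i}z)$ on $[i+N,i^+-N]$. By Proposition~\ref{push}(b) and the choice of $N'$,
\begin{equation}\label{core}
 \pi_I\sigma^kp(x)=\pi_I\varphi(S^{k-i}z)\quad\text{for all $k$ in the core and all $z\in v_i$.}
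\end{equation}

Each block has more than $n'$ sites, and $2N'$ of them lie outside its core. The blocks within distance $R$ of a given moving site contain at most $2R+4n'+1$ sites in total, and moving sites are more than $\nu'$ apart. Thus, among any $M$ consecutive sites, at most $\eta M/5+O(1)$ lie outside the cores of clean blocks. The error term does not depend on $x$. We draw two conclusions:
\begin{enumerate}[(1)]
\item there are clean blocks arbitrarily far to the right;
\item there is $M$ such that, for every $x\in W'$, the cores of clean blocks contained in $[0,M)$ cover all but at most $\eta M/4$ of its sites.
\end{enumerate}

\smallskip\noindent\emph{Proof of (b), (d) and (e).}
By (1), the word $u$ occurs in $f(x)$ within $[0,\infty)$. So (b) follows from Proposition~\ref{push}(a).

For (d), take $x=v=\varphi'(z)$. Then $S^iz\in v_i$ for every $i$, and \eqref{core} gives
\[
 \pi_Ip\varphi'(S^kz)=\pi_I\varphi(S^kz)
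\]
for every $k$ in a core. By (2), this equality fails for at most $\eta M/4$ values of $k\in[0,M)$. Integrating over $z$ with respect to an invariant measure gives (d).

For (e), let $\theta(x)$ be the frequency vector of $(\pi_I\sigma^kp(x))_{0\le k<M}$. By \eqref{core} and the choice of $m_1$, the frequency vector over the core of a clean block is within $\eta/2$ of $\cP$. By convexity, the same holds over the union of the cores in (2). Including the remaining sites changes the vector by at most $2\cdot\eta/4$. So $\theta(x)$ lies in the closed $\eta$-neighbourhood of $\cP$, for every $x\in W'$. This neighbourhood is convex. Hence, for $\xi\in\cM(\sigma|_{W'})$, it also contains
\[
 \int\theta\,d\xi=(\xi\{\pi_Ip=b\})_b.
\]
This is (e), and the proof is complete.\qed

\end{document}
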